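\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{lemA}{Lemma A1}
\newtheorem*{lemB}{Lemma A2}
\newtheorem*{key}{Key Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title{The $L^2$-range of the Poisson transform on\\ reductive homogeneous spaces}
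\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a linear semisimple Lie group and $H$ any reductive algebraic subgroup. Let $\cP$ be a Poisson transform from an irreducible unitary representation of $G$ to the sections of a homogeneous Hermitian bundle over $G/H$. Suppose that, for one $K$-finite vector $v$, the integral of $|\cP v|^2$ over the ball of radius $R$ has order $R^d$. We prove that $\cP$ is then an isomorphism from the whole Hilbert space onto the corresponding eigensections of growth $O(R^d)$. This is the characterization that Strichartz proposed for Riemannian symmetric spaces. When $G/H$ is real spherical, in particular when it is a semisimple symmetric space, we describe all eigensections of polynomial mean-square growth, for every infinitesimal character and every exponent.
\end{abstract}

\section{Introduction and main results}

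Let $G$ be a connected noncompact linear semisimple Lie group, that is, the identity component of $\mathbf G(\R)$ for a connected semisimple algebraic group $\mathbf G$. Let $K$ be a maximal compact subgroup. Let $H$ be a closed unimodular subgroup, and let $Z=G/H$, with base point $z_0$ and invariant measure $dx$. We call $Z$ \emph{reductive} if $H$ is open in $G\cap\mathbf H(\R)$ for a reductive $\R$-subgroup $\mathbf H$ of $\mathbf G$.

A finite dimensional unitary representation $\sigma$ of $H$ defines a Hermitian bundle over $Z$. Its sections are the vector valued functions on $G$ with $F(gh)=\sigma(h)^{-1}F(g)$.

Let $(\pi,\cH)$ be an irreducible unitary representation of $G$, and $V$ its space of $K$-finite vectors. By a \emph{Poisson transform} we mean a nonzero $(\fg,K)$-homomorphism
\[
\cP:V\longrightarrow C^\infty(Z,\sigma).
\]
Each nonzero $\eta\in\operatorname{Hom}_H(\cH^\infty,\sigma)$ gives one, by $\cP v(g)=\eta(\pi(g)^{-1}v)$. Let $\cE_\cP$ be the closure of $\cP V$ in $L^2_{\rm loc}(Z,\sigma)$. If $H=K$ and $\pi$ belongs to the principal series, then $\cH$ is a space of $L^2$-sections on the boundary and $\cP$ is the classical Poisson integral. For line bundles and real regular parameter, $\cE_\cP$ is then the joint eigenspace of the invariant differential operators \cite{Sh}. The problem is to recognize, from its growth, whether an element of $\cE_\cP$ comes from a vector of $\cH$.

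Strichartz \cite{St} solved this problem for functions on real hyperbolic spaces and conjectured the answer for $G/K$. Ionescu \cite{Io} treated rank one. Kaizuka proved the conjecture in \cite{Ka1} and treated singular parameters in \cite{Ka2}. Boussejra, Imesmad and Ouald Chaib \cite{BIO}, whose paper is our starting point, obtained the result for line bundles over complex Grassmann manifolds. Several bundles in rank one were handled in \cite{BO,BKo1,BKo2}.

Much less is known when $H$ is not compact. Ankabout \cite{An} proved asymptotic orthogonality relations on reductive symmetric spaces, for $K$-finite functions and regular parameters. In the group case, Kazhdan and Yom Din \cite{KY} conjectured such relations for all vectors and proved them in some cases. The $K$-finite real case is due to Aubert and La Rosa \cite{AL}. In this paper we solve the problem on every reductive homogeneous space.

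Let $\ell(g)$ be the distance from $eK$ to $gK$ in $G/K$, and let $r_0(x)=\min\{\ell(g):gz_0=x\}$. A \emph{radius} on $Z$ is a function $r\ge0$ such that
\begin{equation}\label{rad}
|r(gx)-r(x)|\le C\ell(g),\qquad r_0(x)\le C(1+r(x)).
\end{equation}
The function $r_0$ is a radius. A reductive space also has an \emph{algebraic radius}, defined in Section 2. Fix a radius, put $B(R)=\{r\le R\}$, and for real $d\ge0$ set
\[
Q_R(F)=\int_{B(R)}|F|^2dx,\qquad
\|F\|_{*,d}^2=\sup_{R\ge1}\frac{Q_R(F)}{R^d},\qquad
M_d(F)^2=\limsup_{R\to\infty}\frac{Q_R(F)}{R^d}.
\]
For a space $\cE$ of sections we write $\cE^d=\{F\in\cE:\|F\|_{*,d}<\infty\}$. This space does not depend on the radius.

Let $\Delta_K\ge0$ be the Casimir operator of $K$, and let $V_n\subset V$ be the finite dimensional subspace on which $\Delta_K\le n^2$. Let $N\ge1$ be the size of the infinitesimal character of $\pi$, see \eqref{N}.

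\begin{theorem}\label{main}
Let $Z$ be reductive and let $\cP$ be a Poisson transform. Suppose that $c=M_d(\cP v_0)$ is finite and nonzero for one unit vector $v_0\in V$.
\begin{itemize}
\item[(i)] $\cP$ extends continuously to $\cH$, and for every $f\in\cH$
\begin{equation}\label{two}
c\,\|f\|=M_d(\cP f)\le\|\cP f\|_{*,d}\le C\,\mathbf m\,\|f\|.
\end{equation}
Here $\mathbf m<\infty$ is the maximum of $\|\cP v\|_{*,d}$ on the unit ball of $V_{C_0N}$, and the constants $C,C_0$ do not depend on $\pi$ or $\cP$. If $R^{-d}Q_R(\cP v_0)$ converges, then $R^{-d}Q_R(\cP f)\to c^2\|f\|^2$ for every $f\in\cH$.
\item[(ii)] $\cP$ is a topological isomorphism of $\cH$ onto $\cE^d_\cP$.
\item[(iii)] If $R^{-d}Q_R(\cP v_0)$ converges, then $f$ is recovered from $F=\cP f$ by
\[
f=c^{-2}\lim_{R\to\infty}R^{-d}\,\cP^*(1_{B(R)}F)\qquad\text{in }\cH.
\]
\end{itemize}
\end{theorem}

The theorem requires no regularity of the parameter and no finiteness of multiplicities. The representation $\pi$ need not be induced, nor tempered for $G$.

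The space $Z$ is \emph{real spherical} if a minimal parabolic subgroup has an open orbit on it. Semisimple symmetric spaces are of this type. On such spaces we can treat whole eigenspaces, although these may be reducible and need not be semisimple.

Let $\cE\subset L^2_{\rm loc}(Z,\sigma)$ be any closed $G$-invariant subspace on which the center $\fz$ of the enveloping algebra acts by a character. For example, $\cE$ may be a joint eigenspace of the invariant differential operators. Call $F$ \emph{subexponential} if $e^{-sr}F$ is square integrable for all $s>0$. Let $E$ be the space of $K$-finite subexponential elements of $\cE$. Put $E_j=E\cap\cE^j$ for integers $j\ge0$, and $E_{-1}=0$.

For a unitary representation on $\cH$ and $a\ge0$, let $\cH^{(a)}$ be the Banach space of formal series $f=\sum_nf_n$, with $f_n\in\cH$ and $\Delta_Kf_n=n^2f_n$, such that
\[
\|f\|_{(a)}^2=\sup_{R\ge1}R^{-a}\sum_{\log(n+3)\le R}\|f_n\|^2<\infty .
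\]
Here $n$ runs over the nonnegative square roots of the eigenvalues of $\Delta_K$. Note that $\cH^{(0)}=\cH$.

\begin{theorem}\label{sph}
Let $Z$ be reductive and real spherical.
\begin{itemize}
\item[(i)] $E=E_J$ for some $J$. If $F\in E_j\setminus E_{j-1}$, then $Q_R(F)\asymp R^j$ for large $R$, and $R^{-j}Q_R(F)$ converges when the radius is algebraic. The quotient $E_j/E_{j-1}$ is the space of $K$-finite vectors of a unitary representation $\cH_j$ of finite length.
\item[(ii)] There are $K$-equivariant linear liftings $S_j:E_j/E_{j-1}\to E_j$ such that, for every real $d\ge0$, the map
\[
\bigoplus_{0\le j\le d}\cH_j^{(d-j)}\longrightarrow\cE^d,\qquad (f_j)\longmapsto\sum_n\sum_jS_jf_{j,n},
\]
is a topological isomorphism. The series converges in $L^2_{\rm loc}$.
\end{itemize}
\end{theorem}

\noindent\textbf{Consequences.}
By (i), on these spaces the hypothesis of Theorem \ref{main} holds, with an integer $d$, for every Poisson transform with subexponential values. This covers all transforms that are tempered in the sense of Bernstein \cite{Be2}. For the smallest exponent, Theorem \ref{sph} takes the following form.

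\begin{corollary}\label{cor}
In Theorem \ref{sph}, suppose that $E\ne0$ and let $j$ be the least integer with $E_j\neq0$. Then $\cE^j$ is the direct sum of the $L^2$-ranges of finitely many Poisson transforms, and $M_j$ is an equivalent norm on it. In particular, an element $F\in\cE$ with $Q_R(F)=o(R^j)$ is zero.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] The case $H=K$ covers all homogeneous Hermitian bundles over $G/K$. The case $Z=(G\times G)/G$ gives \cite[Conjecture 1.2]{KY} for our groups, because the radius used there differs from an algebraic radius by a bounded function.
\item[(ii)] Theorem \ref{main} fails if reductivity is dropped, see Remark \ref{ex}. For every closed unimodular $H$, discrete subgroups included, the upper bound holds with a logarithmic loss in the $K$-type (Corollary \ref{log}).
\item[(iii)] We do not compute $c$ and $d$, and we do not compare $\mathbf m$ with $c$ uniformly in $\pi$. So we do not recover the explicit $c$-function bounds of \cite{Ka1,BIO}. Estimate \eqref{two} reduces such bounds to the $K$-types of size $O(N)$.
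\end{itemize}
\end{remark}

We now outline the proof. The arguments of \cite{Ka1,BIO} use the Plancherel formula, the Radon transform and estimates of spherical functions. These tools are not available on a general $Z$. We use instead the fact that an eigenvector of large $K$-type $n$ is microlocally concentrated on the nilpotent cone, together with two properties of a nilpotent element $\xi$.

First, $\xi$ is conjugate to arbitrarily small elements. This lets us cut a vector of $K$-type $n$ into almost orthogonal pieces and move each piece, by a bounded element of $G$, to $K$-types at most $n/2$. Iteration gives the Key Lemma of Section 3, which controls the balls with $R\ge\varepsilon\log n$.

Second, $\exp(t\xi)$ moves the points of a reductive space along polynomial curves, which spend little time in a compact set. In Section 4 we deduce that the balls with $R\le\varepsilon\log n$ carry very little mass.

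Section 5 contains the asymptotic formulas, and Section 6 the proofs of the main theorems. Two technical lemmas are proved in the Appendix.

\section{Notation and preliminaries}

Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, $\theta$ the Cartan involution, $(\cdot,\cdot)$ the Killing form and $|X|^2=-(X,\theta X)$. Choose an orthonormal basis $(Y_j)$ adapted to $\fk\oplus\fp$, and put $\epsilon_j=(Y_j,Y_j)$. Set
\[
\Omega=\sum_j\epsilon_jY_j^2,\qquad \Delta_K=-\sum_{Y_j\in\fk}Y_j^2,\qquad \Delta=-\sum_jY_j^2=2\Delta_K-\Omega .
\]
We write $P_n$ for the projection onto the finitely many $K$-types on which $\Delta_K\le n^2$.

An element $u\in\mathcal U(\fg)$ of order $l$ has a symbol $p_u$. It is the homogeneous polynomial of degree $l$ on $\fg$ obtained by replacing each $Y$ by $i(\xi,Y)$. The symbols of $\Delta_K$ and $\Delta$ are $|\xi_\fk|^2$ and $|\xi|^2$. Fix finitely many $z_i\in\fz$ of orders $l_i\geq1$, with $\Omega$ among them, whose symbols $p_i$ are real and generate the invariant polynomials. The common zero set of the $p_i$ is the nilpotent cone $\cN$. For a character $\chi$ of $\fz$ put
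\begin{equation}\label{N}
N=N(\chi)=\max\big(1,\max_i|\chi(z_i)|^{1/l_i}\big).
\end{equation}
We rescale $\ell$ so that $|r(gx)-r(x)|\le\ell(g)$. Recall that $\ell(g)\asymp\log\|\Ad g\|$. In Sections 2--4, the constants $C$ do not depend on the representation or on $\chi$.

\subsection{Controlled representations}
Let $0\le s\le1$. A continuous representation $\Pi$ on a Hilbert space is \emph{$s$-controlled} if $\|\Pi(g)\|\le e^{s\ell(g)}$ for all $g$. Then $K$ acts unitarily. Moreover $e^{-2\ell(g)}\le\Pi(g)^*\Pi(g)\le e^{2\ell(g)}$, so that
\begin{equation}\label{almost}
\|\Pi(g)^*-\Pi(g^{-1})\|\le C\ell(g)\qquad\text{for $g$ in a fixed compact set.}
\end{equation}
Our main example is left translation on the space $L^2_\psi$ of sections with $\int|F|^2e^{-2\psi}dx<\infty$, where $|\psi(gx)-\psi(x)|\le s\ell(g)$. We denote the norm of $L^2_{sr}$ by $\|\cdot\|_s$. It decreases as $s$ increases. Since $\|F\|_s^2=2s\int_0^\infty e^{-2sR}Q_R(F)\,dR$, we have
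\begin{equation}\label{abel}
Q_R(F)\le e^2\|F\|_{1/R}^2,\qquad \|F\|_s^2\le Cs^{-d}\|F\|_{*,d}^2\quad(0<s\le1).
\end{equation}

A $K$-finite $\fz$-eigensection $F$ is annihilated by a nonzero polynomial in $\Delta$, so it is real analytic. By Harish-Chandra's theorem \cite[Theorem 1]{HC}, $F=\Pi(\alpha)F$ for some $\alpha\in C_c^\infty(G)$. Hence $F$ is a smooth vector of every space $L^2_\psi$ that contains it. Also $\|F\|_{*,d}<\infty$ implies $\|uF\|_{*,d}<\infty$ for all $u\in\mathcal U(\fg)$.

\begin{lemma}\label{an}
Let $V$ be an admissible $(\fg,K)$-module with an infinitesimal character, and let $\eta$ be a $(\fg,K)$-map from $V$ to the smooth vectors of a controlled representation $\Pi_2$.
\begin{itemize}
\item[(i)] The closure of $\eta V$ is $G$-invariant, and its space of $K$-finite vectors is $\eta V$.
\item[(ii)] If $V$ is the space of $K$-finite vectors of a controlled representation $\Pi_1$, then $P_n\Pi_2(g)\eta v=\eta P_n\Pi_1(g)v$ for $v\in V$ and $g\in G$.
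\end{itemize}
\end{lemma}
\begin{proof}
The orbit maps of $v$ and $\eta v$ are weakly analytic, by ellipticity of $\Delta$. If $w\perp\eta V$, then $\langle\Pi_2(g)\eta v,w\rangle$ vanishes to infinite order at the identity, hence everywhere. This and admissibility give (i). The two sides in (ii) are weakly analytic and have the same derivatives at the identity.
\end{proof}

\subsection{Reductive spaces}
Let $Z$ be reductive. The Killing form is nondegenerate on the isotropy algebra $\fh_x$ of each $x\in Z$. Let $\pr_x:\fg\to\fh_x$ be the projection along the Killing complement.

The variety $\mathbf G/\mathbf H$ is affine, so it is a closed orbit in a representation defined over $\R$. This gives a proper equivariant immersion $\iota:Z\to U$ into a finite dimensional real representation. We give $U$ an inner product for which $\fk$ acts by skew operators and $\fp$ by symmetric ones.

The function $r=\frac12\log(1+|\iota|^2)$ is a radius, which we call \emph{algebraic}. The first inequality in \eqref{rad} is clear. For the second, consider
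\[
t\longmapsto\sup_{y\in\iota(Z),\,|y|\le t}\ \min\{\|\Ad g\|:g\,\iota(z_0)=y\}.
\]
This function is finite and semialgebraic, so it grows at most polynomially. Since $H$ has finite index in the stabilizer of $\iota(z_0)$, the inequality follows.

\subsection{An operator calculus}
We need an elementary form of the calculus of Nelson and Venkatesh \cite{NV}. Let $\Pi$ be controlled. A \emph{symbol} is a smooth function $a(\xi)$ on $\fg$ supported in $|\xi|\le6$.

When $\Pi$ is left translation on $L^2_\psi$, we also allow $a$ to depend on $x\in Z$, and functions of $x$ act by multiplication. We write $Ya(x,\xi)=\frac{d}{dt}a(\exp(-tY)x,\xi)|_{t=0}$. We require that for each $k$ the supremum $[a]_k$ of the derivatives $|Y_{j_1}\cdots Y_{j_l}\partial_\xi^\alpha a|$ of total order at most $k$ be finite.

Write $a=\int_\fg\hat a(X)e^{i(\xi,X)}dX$. Fix a real even $\kappa\in C_c^\infty(\fg)$, equal to $1$ near $0$ and supported in an open ball on which $\exp$ is a diffeomorphism. For $0<h\le1$ put
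\[
\Op(a)=\Op_h(a)=\int_\fg\hat a(X)\,\kappa(hX)\,\Pi(\exp hX)\,dX .
\]

\begin{lemA}
Let $a,b$ be symbols.
\begin{itemize}
\item[(i)] $\|\Op(a)\|\le C[a]_k$, and the range of $\Op(a)$ consists of smooth vectors.
\item[(ii)] If $u\in\mathcal U(\fg)$ has order $l$, then $h^lu\Op(a)$ and $\Op(a)h^lu$ are both equal to $\Op(p_ua)+O(h)$.
\item[(iii)] $\Op(a)\Op(b)=\Op(ab)+O(h)$ and $\Op(a)^*=\Op(\bar a)+O(h)$.
\item[(iv)] If $a$ does not depend on $x$ and $a^g=a\circ\Ad g^{-1}$ is a symbol, then $\Pi(g)\Op(a)=\Op(a^g)\Pi(g)+O(h)$.
\end{itemize}
Each $O(h)$ is an operator of norm at most $Ch[a]_k$, or $Ch[a]_k[b]_k$ for the product. The constants $C,k$ may depend on $u$ and $g$, but not on $\Pi$, $h$, $a$ or $b$.
\end{lemA}

The proof is given in the Appendix. We fix a symbol $\omega(\xi)$ with $0\le\omega\le1$, equal to $1$ for $|\xi|\le2$ and supported in $|\xi|\le3$.

\section{Uniform comparison of controlled representations}

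We first locate an eigenvector in $\fg$.

\begin{lemma}\label{loc}
Let $w$ be a smooth vector of a controlled representation, with $zw=\chi(z)w$ for $z\in\fz$ and $P_nw=w$. Suppose that $n\ge N$ and put $h=1/n$. Then
\[
\|\Op(p_ia)w\|\le ChN[a]_k\|w\|,\qquad \|w-\Op(\omega)w\|\le Ch\|w\|.
\]
\end{lemma}
\begin{proof}
The first bound follows from Lemma A1(ii), because $h^{l_i}|\chi(z_i)|\le hN$.

Let $0<t\le h$. On the span of the $\Delta_K$-eigencomponents of $w$, the operator $t^2\Delta$ is normal and has norm at most $3$. The symbol $a(\xi)=\omega(\xi/2)-\omega(\xi)$ is supported in $|\xi|^2\ge4$. For $|\zeta|=7/2$, apply Lemma A1(ii) to the vector $(t^2\Delta-\zeta)^{-1}w$. This gives
\[
\Op_t\Big(\frac{a}{|\xi|^2-\zeta}\Big)w=\Op_t(a)(t^2\Delta-\zeta)^{-1}w+O(t\|w\|).
\]
The left side is holomorphic for $|\zeta|<4$. Integrating over the circle, we obtain $\Op_t(a)w=O(t\|w\|)$. Now $\Op_t(a)=\Op_{t/2}(\omega)-\Op_t(\omega)$, and $\Op_t(\omega)w\to w$ as $t\to0$. Summing over $t=2^{-j}h$ gives the second bound.
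\end{proof}

\begin{key}
There are constants $C$ and $C_0\geq1$ with the following property. Let $\Pi_1,\Pi_2$ be $s$-controlled. Suppose that $\Pi_1$ is admissible, with infinitesimal character $\chi$ and space of $K$-finite vectors $V$. Let $\eta$ be a $(\fg,K)$-map from $V$ to the smooth vectors of $\Pi_2$. Then, with $n_0=C_0N$,
\[
\big\|\eta|_{V_n}\big\|\le C\,(n/n_0)^{Cs}\,\big\|\eta|_{V_{n_0}}\big\|\qquad(n\ge n_0).
\]
\end{key}

A bound by some power of $n$ follows from the Casselman--Wallach theorem; see \cite{BK}, and \cite{BG,GK} for quantitative versions. We need the exponent to be $O(s)$ and the constant to stay bounded as $s\to0$. The idea of lowering the $K$-type by conjugating nilpotent elements has a $p$-adic precedent in Howe \cite{Ho}.

\begin{proof}
By the Jacobson--Morozov theorem, $0$ lies in the closure of every nilpotent orbit. We can therefore cover the compact set $\cN\cap\{|\xi|\le3\}$ by finitely many open sets $O_j$, and find $g_j\in G$ with $\Ad(g_j)O_j\subset\{|\xi|<1/4\}$. Choose real $\vartheta_j\in C_c^\infty(O_j)$ with $\sum\vartheta_j^2=1$ near this compact set, and put $a_j=\omega\vartheta_j$. These choices depend only on $G$.

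Let $\Pi$ be $s$-controlled, and let $w$ and $h=1/n$ be as in Lemma \ref{loc}. The support of $\omega^2-\sum a_j^2$ does not meet $\cN$, so this symbol is a sum of multiples of the $p_i$. Lemmas A1 and \ref{loc} give
\begin{equation}\label{split}
\sum_j\|\Op(a_j)w\|^2=\big(1+O(hN)\big)\|w\|^2 .
\end{equation}

Next we claim that, for $b=a_j^{g_j}$,
\begin{equation}\label{low}
(1-P_{n/2})\Op(b)=O(h).
\end{equation}
We have $|\xi_\fk|^2<1/16$ on the support of $b$, and $h^2\Delta_K\ge1/4$ on the range of $1-P_{n/2}$. So for $|\zeta|=1/8$, Lemma A1(ii) yields
\[
(1-P_{n/2})\Op\Big(\frac b{|\xi_\fk|^2-\zeta}\Big)=(h^2\Delta_K-\zeta)^{-1}(1-P_{n/2})\Op(b)+O(h).
\]
The first term on the right is holomorphic for $|\zeta|<1/4$. Integration over the circle proves \eqref{low}.

Put $T_j=P_{n/2}\Pi(g_j)\Op(a_j)$. By \eqref{low} and Lemma A1(iv), $T_j=\Pi(g_j)\Op(a_j)+O(h)$. Also $\|\Pi(g_j)^{\pm1}\|\le e^{Cs}$. If $C_0$ is large and $n\ge C_0N$, then \eqref{split} gives
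\begin{equation}\label{step}
e^{-C(s+N/n)}\|w\|^2\le\sum_j\|T_jw\|^2\le e^{C(s+N/n)}\|w\|^2 .
\end{equation}

Let $A(n)=\|\eta|_{V_n}\|$ and $v\in V_n$. By Lemma \ref{an}(ii), $T_j\eta v=\eta T_jv$, and $T_jv\in V_{n/2}$. Use the left inequality of \eqref{step} for $\eta v$ and the right one for $v$. The result is
\[
A(n)\le e^{C(s+N/n)}A(n/2)\qquad(n\ge n_0).
\]
Iterate until the argument falls below $n_0$. There are at most $1+\log_2(n/n_0)$ steps, and the terms $N/n$ that occur have sum at most $2$. Since $A$ is nondecreasing, the lemma follows.
\end{proof}

\begin{corollary}\label{log}
Let $H$ be any closed unimodular subgroup. Let $\cP$ be a Poisson transform with $\|\cP v_0\|_{*,d}<\infty$ for one nonzero $v_0\in V$. Then $\mathbf m<\infty$, and for $n\ge n_0$ and $v\in V_n$ we have
\begin{align}
\|\cP v\|_s^2&\le C\mathbf m^2s^{-d}\|v\|^2&&\text{if }0<s\le1\text{ and }s\log(n/N)\le1,\label{log1}\\
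Q_R(\cP v)&\le C\mathbf m^2\big(R+\log(n/N)\big)^d\|v\|^2&&\text{if }R\ge1.\label{log2}
\end{align}
\end{corollary}
\begin{proof}
Since $V=\mathcal U(\fg)v_0$, every $\cP v$ has finite norm $\|\cdot\|_{*,d}$. Hence $\mathbf m<\infty$. For \eqref{log1}, apply the Key Lemma to $\pi$ and $L^2_{sr}$, and use \eqref{abel} on $V_{n_0}$. For \eqref{log2}, take $1/s=R+\log(n/N)$.
\end{proof}

\begin{remark}\label{ex}
Some loss in $n$ is unavoidable. Let $G=SL(2,\R)$ act on $Z=(\R^2\setminus0)/\pm1$, with coordinates $e^t(\cos\phi,\sin\phi)$ and radius $|t|$. The functions $e_k^\lambda=e^{(\lambda-1)t+2ik\phi}$, $k\in\mathbb Z$, span a principal series. The standard intertwining operator sends $e_k^\lambda$ to $c_k(\lambda)e_k^{-\lambda}$, where $c_k(\lambda)=\prod_{0\le l<|k|}\frac{2l+1+\lambda}{2l+1-\lambda}$. Letting $\lambda\to0$ in $(e_k^\lambda-c_k(\lambda)e_k^{-\lambda})/2\lambda$ gives a Poisson transform
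\[
\cP e_k^0=\Big(t-\sum_{0\le l<|k|}\frac1{2l+1}\Big)e^{-t+2ik\phi}.
\]
The $e_k^0$ are orthonormal and $0<M_3(\cP e_0^0)<\infty$, but $Q_1(\cP e_k^0)\asymp\log^2|k|$ for large $|k|$.
\end{remark}

\section{Fourier restriction theorem}

From now on $Z$ is reductive. The aim of this section is to remove the logarithm from \eqref{log2}.

\begin{theorem}[Fourier restriction theorem]\label{restr}
Let $\cP$ be a Poisson transform with $\|\cP v_0\|_{*,d}<\infty$ for one nonzero $v_0\in V$. Then $\cP$ extends to $\cH$, and $\|\cP f\|_{*,d}\le C\mathbf m\|f\|$. Equivalently,
\[
\|\cP^*F\|\le C\,\mathbf m\,R^{d/2}\|F\|_{L^2}
\]
for all $R\ge1$ and all square integrable sections $F$ supported in $B(R)$.
\end{theorem}

The proof rests on the following estimate. It is a quantitative form of propagation of singularities \cite[Chapter 26]{Hor} for the Casimir operator.

\begin{proposition}\label{esc}
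There are $\varepsilon,L_0,C>0$, depending only on $Z$, $\sigma$ and $r$, with the following property. Let $F$ be a smooth section with $zF=\chi(z)F$ for $z\in\fz$ and $\Delta_KF=n^2F$. If $\chi(\Omega)$ is real and $L=\log(n/N)\ge L_0$, then
\[
Q_{\varepsilon L}(F)\le Ce^{-\varepsilon L}\,\|F\|_{1/L}^2 .
\]
\end{proposition}

\begin{proof}
Put $h=1/n$ and $R=\varepsilon L$. We shall choose $\varepsilon$ at the end, and then $L_0$ so large that $R$ is large. The other constants do not depend on these two choices.

We work in $L^2_\psi$ with $\psi=\max(r-L,0)$. Its weight is $1$ on $B(L)$, and its norm is at most $e\|\cdot\|_{1/L}$. So we may assume that $F$ has norm $1$ in $L^2_\psi$. Set
\[
W(a)=\langle\Op(a)F,F\rangle .
\]
Call a symbol \emph{moderate} if $[a]_k\le e^{C_kR}$ for each $k$. Write $A\approx A'$ if $|A-A'|\le e^{CR-L}$, and note that $h\le hN=e^{-L}$. Fix $\gamma\in C_c^\infty((-1,1))$ with $0\le\gamma\le1$ and $\gamma=1$ on $[-\frac12,\frac12]$.

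Every $x\in B(R+4)$ is of the form $gz_0$ with $\ell(g)\le CR$, and $\pr_x=\Ad(g)\pr_{z_0}\Ad(g)^{-1}$. Hence $\pr_x$ and its derivatives are $O(e^{CR})$ on $B(R+4)$. The kernel of $\xi\mapsto\xi\cdot\iota(z_0)$ is $\fh$. So there is $C_1$ such that
\begin{equation}\label{geo}
|\iota(x)|\le e^{C_1R},\qquad |\xi\cdot\iota(x)|\ge4e^{-C_1R}|\xi-\pr_x\xi|\qquad(x\in B(R+4),\ \xi\in\fg).
\end{equation}
Put $T=e^{(2C_1+1)R}$.

\medskip
\noindent\textbf{Step 1: localization near the nilpotent cone.}
The polynomial $p=(|\xi_\fk|^2-1)^2+\sum p_i^2$ has zero set $\cN_1=\cN\cap\{|\xi|=\sqrt2\}$. Let $\mu=\dim(U\oplus\fg)$ and
\[
\beta(\xi)=\omega(\xi)\,\gamma(T^{C_2}p(\xi)).
\]
By the \L ojasiewicz inequality we can fix $C_2$ so that each $\xi\in\operatorname{supp}\beta$ is within $CT^{-2\mu-3}$ of some $\xi_0\in\cN_1$. In particular $5/4\le|\xi|\le2$.

On $U\oplus\fg$, the operator $\exp t\xi_0$ is a polynomial in $t$ of degree at most $\mu$, with bounded coefficients. We have
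\[
\exp t\xi-\exp t\xi_0=\int_0^t\exp((t-\tau)\xi_0)(\xi-\xi_0)\exp(\tau\xi)\,d\tau .
\]
For $|t|\le T$ this identity gives first $\|\exp t\xi\|\le CT^\mu$, and then
\begin{equation}\label{duh}
\|\exp t\xi-\exp t\xi_0\|+\|\xi\exp t\xi-\xi_0\exp t\xi_0\|\le T^{-1}.
\end{equation}

Convolve $1_{B(R+1)}$ and $1_{B(R+3)}$ with a fixed smooth probability density on $G$ supported in $\{\ell\le1\}$. We get functions $\varphi,\tilde\varphi$ with values in $[0,1]$ and uniformly bounded derivatives. The first equals $1$ on $B(R)$ and is supported in $B(R+2)$. The second equals $1$ on $B(R+2)$ and is supported in $B(R+4)$.

By Lemma \ref{loc}, $\langle\varphi F,F\rangle\approx W(\varphi\omega)$. The symbol $\varphi(\omega-\beta)$ is the product of $p$ and a moderate symbol. By Lemmas A1(ii) and \ref{loc} and the equation $h^2\Delta_KF=F$, it follows that
\begin{equation}\label{s1}
Q_R(F)\le\langle\varphi F,F\rangle\approx W(\varphi\beta).
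\end{equation}

\noindent\textbf{Step 2: localization away from the isotropy algebra.}
Put $\nu_j(x,\xi)=(\xi,\pr_xY_j)$ and $\nu=\sum\nu_j^2=|\pr_x\xi|^2$. Define the moderate symbol
\[
a=\varphi\,\beta\,\gamma(\nu).
\]
Write $\pr_xY_j=\sum_lm_{lj}(x)Y_l$, and let $D_j=\tilde\varphi\sum_lm_{lj}Y_l$. At $x=gz_0$, the operator $D_j$ acts on sections as the matrix $\tilde\varphi(x)\,d\sigma(\Ad(g)^{-1}\pr_xY_j)$. So it is bounded, with $\|D_j\|\le e^{CR}$.

If $a'$ is moderate and supported over $B(R+2)$, Lemma A1(ii) gives
\[
\Op(i\nu_ja')=hD_j\Op(a')+O(he^{CR})=O(he^{CR}).
\]
We have $\varphi\beta-a=\sum_j\nu_ja_j'$, where $a'_j=\nu_j\varphi\beta(1-\gamma(\nu))/\nu$ is moderate. Hence
\begin{equation}\label{s2}
W(\varphi\beta)\approx W(a).
\end{equation}
On the support of $a$ we have $|\xi-\pr_x\xi|\ge1/4$. So by \eqref{geo},
\begin{equation}\label{speed}
|\iota(x)|\le e^{C_1R},\qquad|\xi\cdot\iota(x)|\ge e^{-C_1R}\qquad\text{on }\operatorname{supp}a.
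\end{equation}

\noindent\textbf{Step 3: propagation.}
For $0\le t\le T$ let $a_t(x,\xi)=a(\exp(-t\xi)x,\xi)$. With $g=\exp(-t\xi)$, a derivative along $Y$ in the variable $x$ becomes a derivative of $a$ along $\Ad(g)Y$. A derivative in $\xi$ in the direction $\zeta$ involves
\[
(\partial_\zeta g)g^{-1}=-\int_0^t\Ad(\exp(-\tau\xi))\zeta\,d\tau .
\]
Higher derivatives give iterated integrals of the same kind. By Step 1, all of them are $O(T^C)$ on $\operatorname{supp}\beta$. Thus $a_t$ is moderate, uniformly in $t$. Since $\ell(g)\le CR$, it is supported over $B(CR)$. We require $\varepsilon$ to be so small that this ball lies in $B(L)$.

The operator $\Omega$ commutes with translations. Therefore
\[
[\Omega,\Op(a_t)]=\sum_j\epsilon_j\big(2Y_j\Op(Y_ja_t)-\Op(Y_j^2a_t)\big).
\]
Since $\sum_j\epsilon_j(\xi,Y_j)Y_ja_t=\partial_ta_t$, Lemma A1(ii) gives
\[
h[\Omega,\Op(a_t)]=2i\Op(\partial_ta_t)+O(he^{CR}).
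\]
The section $\Op(a_t)F$ is smooth and compactly supported in $B(L)$, where the weight is $1$. The operator $\Omega$ is formally symmetric and $\chi(\Omega)$ is real. Hence $\langle[\Omega,\Op(a_t)]F,F\rangle=0$, and so $\partial_tW(a_t)\approx0$. Integration in $t$ gives
\begin{equation}\label{s3}
W(a)\approx W(b),\qquad\text{where}\quad b=\frac1T\int_0^Ta_t\,dt .
\end{equation}

\noindent\textbf{Step 4: the average is small.}
Fix $(x,\xi)$ and let $I=\{t\in[0,T]:a_t(x,\xi)\ne0\}$. Suppose that $I$ contains a point $t_0$. We compare the curve $y(t)=\exp(-t\xi)\iota(x)$ with the polynomial curve $\tilde y(t)=\exp((t_0-t)\xi_0)y(t_0)$. By \eqref{duh} and \eqref{speed},
\[
|y-\tilde y|+|y'-\tilde y'|\le T^{-1}e^{C_1R}\le\tfrac12e^{-C_1R}\quad\text{on }[0,T].
\]
Thus $|\tilde y|\le2e^{C_1R}$ and $|\tilde y'|\ge\frac12e^{-C_1R}$ on $I$. Each coordinate of $\tilde y$ has at most $\mu$ intervals of monotonicity, so $\int_I|\tilde y'|\,dt\le Ce^{C_1R}$. It follows that $I$ has measure at most $C_3e^{2C_1R}$. Therefore
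\[
0\le b\le\delta:=C_3e^{-R}.
\]
The real symbol $b_1=\omega\sqrt{2\delta-b}$ is moderate, and $b_1^2=2\delta\omega^2-b$. By Lemma A1,
\[
0\le\|\Op(b_1)F\|^2\approx2\delta W(\omega^2)-W(b).
\]
Together with \eqref{s1}, \eqref{s2} and \eqref{s3}, this gives $Q_R(F)\le Ce^{-R}+e^{CR-L}$. It remains to take $\varepsilon\le1/(C+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{restr}]
The eigenspaces of $\Delta_K$ are orthogonal in $\cH$ and in $L^2(B(R))$. So it is enough to show that $Q_R(\cP v)\le C\mathbf m^2R^d$ for $R\geq1$ and unit vectors $v$ with $\Delta_Kv=n^2v$.

This is clear for $n\le n_0$. Otherwise put $L=\log(n/N)$. If $L\le L_0$ or $R\ge\varepsilon L$, the bound follows from \eqref{log2}. In the remaining case Proposition \ref{esc} applies, because $\pi$ is unitary. With \eqref{log1} it gives
\[
Q_R(\cP v)\le Ce^{-\varepsilon L}\|\cP v\|_{1/L}^2\le Ce^{-\varepsilon L}L^d\mathbf m^2\le C\mathbf m^2.\qedhere
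\]
\end{proof}

\section{Asymptotic formulas}

For $\phi\in C_c^\infty(\R)$ put
\[
I_R^\phi(F,F')=R^{-d}\int_Z\phi(r/R)\langle F,F'\rangle\,dx .
\]
Let $F,F'$ be $K$-finite eigensections with finite norm $\|\cdot\|_{*,d}$. Translating both by $g$ replaces $r(x)$ by $r(gx)$. For $\ell(g)\le1$, this changes $I_R^\phi(F,F')$ by $O(\ell(g)/R)$. Differentiating at the identity, we get
\begin{equation}\label{inv}
I_R^\phi(YF,F')+I_R^\phi(F,YF')=O(1/R)\qquad(Y\in\fg).
\end{equation}
We combine this with Schur's lemma, following \cite[Proposition 2.3]{KY}.

\begin{proposition}\label{schur}
Let $\cP$ be as in Theorem \ref{restr}. The upper and lower limits of $R^{-d}Q_R(\cP f)$, as $R\to\infty$, do not depend on the unit vector $f\in\cH$.
\end{proposition}
\begin{proof}
By Theorem \ref{restr}, the forms $I_R^\phi(\cP\,\cdot,\cP\,\cdot)$ on $\cH$ are uniformly bounded. By \eqref{inv}, every weak limit point as $R\to\infty$ is $(\fg,K)$-invariant on $V$. It is therefore a multiple of the inner product. So for unit vectors $f,f'$,
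\[
I_R^\phi(\cP f,\cP f)-I_R^\phi(\cP f',\cP f')\longrightarrow0 .
\]
Given $t>1$, choose $\phi$ with $1_{[0,1]}\le\phi\le1_{[0,t]}$ on $[0,\infty)$. Then $Q_R(\cP f)\le Q_{tR}(\cP f')+o(R^d)$. Divide by $R^d$, take upper or lower limits, and let $t\to1$. Exchanging $f$ and $f'$ finishes the proof.
\end{proof}

In the real spherical case we use the following lemma, whose proof is in the Appendix.

\begin{lemB}
Let $Z$ be reductive and real spherical, with an algebraic radius. Let $\chi$ be a character of $\fz$.
\begin{itemize}
\item[(i)] The $\chi$-eigensections with $P_nF=F$ form a finite dimensional space.
\item[(ii)] If $F$ is a $K$-finite subexponential $\chi$-eigensection, then $s\mapsto\|F\|_s^2$ extends to a meromorphic function on $\C$.
\end{itemize}
\end{lemB}

\begin{proof}[Proof of Theorem \ref{sph}(i)]
Any two radii satisfy $1+r\asymp1+r'$, so we may take $r$ algebraic. Let $0\ne F\in E$. The function $\|F\|_s^2$ is positive and decreasing for $s>0$. By Lemma A2, it is asymptotic to $As^{-j}$ as $s\to0$, with $A>0$ and an integer $j\ge0$. Since $\|F\|_s^2=\int e^{-2sR}\,dQ_R(F)$, Karamata's Tauberian theorem \cite[XIII.5]{Fe} gives $Q_R(F)\sim 2^jAR^j/j!$.

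Consequently, for all $F\in E_j$, the limit
\begin{equation}\label{norm}
|F|_j^2:=\lim_{R\to\infty}R^{-j}Q_R(F)=\frac{2^j}{j!}\lim_{s\to0}s^j\|F\|_s^2
\end{equation}
exists. It defines a nonnegative $K$-invariant Hermitian form with kernel $E_{j-1}$. With $d=j$, integration by parts shows that $I_R^\phi$ converges to this form multiplied by $-\int_0^\infty\phi'(t)t^jdt$. So the form is $\fg$-invariant, by \eqref{inv}.

The module $E$ is admissible by Lemma A2, and it has an infinitesimal character. Hence it has finite length, and $E=E_J$ for some $J$. Finally, a module of finite length with an invariant inner product is the space of $K$-finite vectors of a unitary representation. For these two theorems of Harish-Chandra, see \cite{Wa}.
\end{proof}

\section{The $L^2$-range of the Poisson transform}

\begin{proof}[Proof of Theorem \ref{main}]
(i) This follows from Theorem \ref{restr} and Proposition \ref{schur}.

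(ii) By (i), only surjectivity remains. As in \cite{BIO}, we truncate the expansion in $K$-types. Let $F\in\cE^d_\cP$. The projection $P_n$ is continuous on $L^2_{\rm loc}$ and $V_n$ has finite dimension. So $P_nF=\cP v_n$ for a unique $v_n\in V_n$, and $P_nv_{n'}=v_n$ for $n'\ge n$. Since $P_n$ is an orthogonal projection in $L^2(B(R))$,
\[
c\|v_n\|=M_d(P_nF)\le M_d(F).
\]
Hence $v_n$ converges to some $f\in\cH$, and $\cP f=\lim P_nF=F$.

(iii) The self-adjoint operators $A_R=R^{-d}\cP^*1_{B(R)}\cP$, $R\ge1$, are uniformly bounded. They commute with $K$, so they preserve each $V_n$. By (i) they converge to $c^2$ on this finite dimensional space. Therefore $A_R\to c^2$ strongly.
\end{proof}

We turn to Theorem \ref{sph}(ii), again with an algebraic radius. From here on, constants may depend on $\cE$, but not on $n$ or $s$. Put $s_n=1/\log(n+3)$.

\begin{lemma}\label{quot}
If $F\in E_j$, $P_nF=F$ and $0<s\le s_n$, then
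\[
\inf_{F'\in E_{j-1}}\|F+F'\|_s\asymp s^{-j/2}|F|_j .
\]
\end{lemma}
\begin{proof}
We first prove this on $P_{n_0}E$, for all $0<s\le1$. There the infimum may be taken over $P_{n_0}E_{j-1}$. Choose a complement $E'_j$ of $P_{n_0}E_{j-1}$ in $P_{n_0}E_j$. It is enough to show that
\[
\Big\|\sum_js^{j/2}F_j\Big\|_s\asymp\sum_j|F_j|_j\qquad(F_j\in E_j').
\]
The upper bound follows from \eqref{abel} and finite dimensionality.

Suppose that the lower bound fails. By compactness there are $F_j$, not all zero, and a sequence $s\to0$ along which $\|\sum s^{j/2}F_j\|_s\to0$. Then also $\|\sum s^{j/2}F_j\|_{ts}\to0$ for each $t\ge1$. But by \eqref{norm},
\[
\|s^{j/2}F_j\|_{ts}\longrightarrow\sqrt{j!}\,(2t)^{-j/2}|F_j|_j .
\]
For large $t$, the first nonzero one of these limits exceeds the sum of the others. This contradicts the triangle inequality.

Now let $\overline{E_j}$ be the closure of $E_j$ in $L^2_{sr}$. By Lemma \ref{an}, $\overline{E_j}/\overline{E_{j-1}}$ is an $s$-controlled representation whose space of $K$-finite vectors is $E_j/E_{j-1}$. Its norm is the infimum in the statement. Apply the Key Lemma, in both directions, to the identity map between this representation and $\cH_j$. The factor $(n/n_0)^{Cs}$ is bounded for $s\le s_n$, and the lemma follows.
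\end{proof}

For $f\in E_j/E_{j-1}$ with $\Delta_Kf=n^2f$, let $S_jf$ be the representative of $f$ with the least norm $\|\cdot\|_{s_n}$. It lies in the same eigenspace of $\Delta_K$. This defines a linear $K$-equivariant lifting $S_j$.

\begin{lemma}\label{lift}
If $f_j\in E_j/E_{j-1}$ satisfy $\Delta_Kf_j=n^2f_j$, and $0<s\le s_n$, then
\[
\Big\|\sum_jS_jf_j\Big\|_s^2\asymp\sum_js^{-j}|f_j|_j^2 .
\]
\end{lemma}
\begin{proof}
We use induction on the largest index $j$ in the sum. The case $j=0$ is Lemma \ref{quot}. The induction hypothesis implies that
\begin{equation}\label{ind}
\|F'\|_s\le C(t/s)^{(j-1)/2}\|F'\|_t\qquad(s\le t\le s_n)
\end{equation}
for all $F'\in E_{j-1}$ with $\Delta_KF'=n^2F'$.

Let $t_k=2^{-k}s_n$, and let $F^k$ be the representative of $f_j$ with the least norm $\|\cdot\|_{t_k}$. Thus $F^0=S_jf_j$. By Lemma \ref{quot}, both $\|F^k\|_{t_k}$ and $\|F^{k+1}-F^k\|_{t_k}$ are at most $Ct_k^{-j/2}|f_j|_j$. The differences lie in $E_{j-1}$, so \eqref{ind} gives
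\[
\|F^0\|_{t_l}\le\|F^l\|_{t_l}+\sum_{k<l}\|F^{k+1}-F^k\|_{t_l}
\le Ct_l^{-j/2}|f_j|_j\Big(1+\sum_{k<l}(t_l/t_k)^{1/2}\Big).
\]
The last sum is bounded. Hence $\|S_jf_j\|_s\le Cs^{-j/2}|f_j|_j$ for all $s\le s_n$, which proves the upper bound.

For the lower bound, let $F=\sum_{i\le j}S_if_i$. Lemma \ref{quot} gives $s^{-j/2}|f_j|_j\le C\|F\|_s$. Therefore $\|F-S_jf_j\|_s\le C\|F\|_s$, and the induction hypothesis applies to $F-S_jf_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sph}(ii)]
Let $F\in\cE^d$, and let $F=\sum F_n$ be its expansion in eigensections of $\Delta_K$. Each $F_n$ is a $K$-finite element of $\cE^d$. By part (i), it has a unique expression $F_n=\sum_{j\le d}S_jf_{j,n}$. By orthogonality, Lemma \ref{lift} and \eqref{abel},
\[
\sum_jR^j\sum_{\log(n+3)\le R}|f_{j,n}|_j^2\le C\|F\|_{1/R}^2\le CR^d\|F\|_{*,d}^2 .
\]
Thus $\|f_j\|_{(d-j)}\le C\|F\|_{*,d}$.

Conversely, let $f_j$ be given with $\|f_j\|_{(d-j)}\le1$, and put $F_n=\sum_jS_jf_{j,n}$. We may assume that $E\ne0$. Then $\chi(\Omega)$ is real, since some $\cH_j$ is nonzero. Choose $C_4\ge1$ so large that, for all $R\ge1$, the inequality $\log(n+3)>C_4R$ implies $L=\log(n/N)\ge L_0$ and $R\le\varepsilon L$.

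For the small $K$-types, \eqref{abel} and Lemma \ref{lift} with $s=1/(C_4R)$ give
\[
\sum_{\log(n+3)\le C_4R}Q_R(F_n)\le C\sum_jR^jR^{d-j}\le CR^d .
\]
For the other $K$-types we use Proposition \ref{esc} and the inequality $1/L\ge s_n$:
\[
Q_R(F_n)\le C(n+3)^{-\varepsilon}\|F_n\|_{s_n}^2\le C(n+3)^{-\varepsilon}\sum_j\log^j(n+3)\,|f_{j,n}|_j^2 .
\]
The terms with $k-1<\log(n+3)\le k$ contribute at most $Ce^{-\varepsilon k}k^d$, which is summable in $k$.

Hence $\sum F_n$ converges in $L^2_{\rm loc}$. Its sum $F$ lies in $\cE$ and satisfies $\|F\|_{*,d}\le C$. The two constructions are inverse to each other.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $S_j$ is the identity of $E_j$, and Theorem \ref{sph} gives $\cE^j\simeq\cH_j$. Restrict this isomorphism to the finitely many irreducible summands of $\cH_j$ to obtain the Poisson transforms. If $F$ corresponds to $f$, then $M_j(F)\ge M_j(P_nF)\ge C^{-1}\|P_nf\|$ for all $n$. So $M_j$ is an equivalent norm.
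\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma A1]
The function $\hat a$ and its derivatives decrease rapidly in $X$, with bounds in terms of the $[a]_k$. The operators $\Pi(\exp hX)$ are uniformly bounded where $\kappa(hX)\ne0$. This gives the bound in (i).

(ii) Write $\Op(a)=\int k_h(X)\Pi(\exp X)\,dX$, where $k_h(X)=h^{-\dim\fg}\hat a(X/h)\kappa(X)$. This kernel is smooth and compactly supported in $X$, so the range consists of smooth vectors.

Multiplying $\Pi(\exp X)$ by $Y\in\fg$, on either side, amounts to applying a smooth vector field in $X$ which equals $\partial_Y$ at $X=0$. On the left we must also commute $Y$ with $k_h$, which differentiates $k_h$ in $x$. Integrate by parts $l$ times and replace $X$ by $hX$. Both operators in (ii) take the form
\[
\int\big(\kappa(hX)\,\widehat{p_ua}(X)+\rho(X)\big)\Pi(\exp hX)\,dX .
\]
In each term of $\rho$, either a derivative has fallen on $x$, on $\kappa$ or on a coefficient, or the term contains the difference between the values of a coefficient at $hX$ and at $0$. So each term is supported where $hX\in\operatorname{supp}\kappa$, and is bounded by $Ch(1+|X|)$ times a derivative of $\hat a$. This proves (ii).

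(iii) Let $b_X=e^{i(\xi,X)}b$, where $hX\in\operatorname{supp}\kappa$. By (ii), the derivative of $\Pi(\exp thX)\Op(b_{(1-t)X})$ with respect to $t\in[0,1]$ has norm at most $Ch(1+|X|)^{k+1}[b]_k$. The same bound therefore holds for $\Pi(\exp hX)\Op(b)-\Op(b_X)$.

Multiply by $\hat a(X)\kappa(hX)$ and integrate. Since $\int\hat a(X)\Op(b_X)\,dX=\Op(ab)$ and $|1-\kappa(hX)|\le Ch|X|$, we get the product formula. For the adjoint, use \eqref{almost} and the change of variable $X\mapsto-X$. Moving a multiplier past $\Pi(\exp hX)$ changes it by at most $Ch|X|$ times the supremum of its first derivatives in $x$.

(iv) The integral defining $\Pi(g)\Op(a)\Pi(g)^{-1}$ is the one defining $\Op(a^g)$, with $\kappa\circ\Ad g^{-1}$ in place of $\kappa$. These two cutoffs agree near $0$.
\end{proof}

Part (i) of Lemma A2 is a form of the finite multiplicity theorem of Kobayashi and Oshima \cite{KO}; see also \cite{KS}. For absolutely spherical spaces, holonomicity of eigenfunctions is proved by Li \cite{Li}. The continuation argument below is Bernstein's \cite{Be1}.

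\begin{proof}[Proof of Lemma A2]
We first find $g_0\in G$ such that no nonzero nilpotent element of $\fp_\C$ is Killing orthogonal to $\Ad(g_0)\fh$. By hypothesis $\fg=\mathfrak q+\Ad(g)\fh$ for some $g$ and some minimal parabolic subalgebra $\mathfrak q=\mathfrak m+\mathfrak a+\mathfrak n$, with $\mathfrak a\subset\fp$. Let $g_t=\exp(-tX)g$, with $X$ in the positive chamber.

Each root vector of $\theta\mathfrak n$ lies in $\Ad(g)\fh$ modulo $\mathfrak q$. It is therefore a limit of elements of $\Ad(g_t)\fh$ as $t\to\infty$. If no $g_t$ had the required property, compactness would give a nonzero nilpotent $\xi\in\fp_\C$ orthogonal to $\theta\mathfrak n$. Since $\theta\xi=-\xi$, it would also be orthogonal to $\mathfrak n$. Then $\xi\in\mathfrak a_\C$, which is impossible.

By the Nullstellensatz, the $p_i$ and the linear forms $(\cdot,Y)$, $Y\in\fk+\Ad(g_0)\fh$, generate an ideal containing all homogeneous polynomials of some degree $l$. This means that a certain matrix, whose entries are regular functions of $g$, is surjective at $g_0$. That matrix has a right inverse over the local ring $\mathcal O_{g_0}$ of $\mathbf G$ at $g_0$.

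Let $\mathcal W$ be the span of the scalar components of the $\chi$-eigensections with $P_nF=F$, regarded as functions on $G$. The left derivatives along $\fk$, the right derivatives along $\fh$, and $\fz$ preserve $\mathcal W$. They generate a finite dimensional algebra $\mathcal A$ of operators on it. At $g$, the right derivative along $Y$ is the left derivative along $-\Ad(g)Y$. So the preceding paragraph and induction on the order give
\begin{equation}\label{fin}
uw\in\sum_{\operatorname{ord}u'<l}\mathcal O_{g_0}\,u'\mathcal Aw\qquad(u\in\mathcal U(\fg),\ w\in\mathcal W).
\end{equation}
Thus finitely many linear functionals of $w$ determine its Taylor series at $g_0$. This proves (i).

For (ii), we pass to a finite cover and assume that $H$ and $\mathbf H$ are connected. The smooth affine variety $\mathbf Z=\mathbf G/\mathbf H$ then has an invariant algebraic volume form. Its ring $\mathcal D$ of differential operators is generated by $\C[\mathbf Z]$ and $\fg$. Let $\Psi=|F|^2$ and $\mathcal M=\mathcal D\Psi$.

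By \eqref{fin} and the Leibniz rule, the derivatives $u\Psi$ span a finite dimensional space over $\C(\mathbf G)$. They are right $H$-invariant. So a minimal linear relation between them, with one coefficient equal to $1$, has $H$-invariant coefficients. Hence $\mathcal M$ has finite rank over $\C(\mathbf Z)$, and it is an integrable connection on a dense affine open subset.

The module $\mathcal M$ is torsion free, because its elements are analytic functions on a connected manifold. It therefore embeds in the direct image of this connection. We now use Bernstein's theorem that direct images preserve holonomicity; in particular, holonomic modules have finite dimensional de Rham cohomology \cite{Be1,Bo}. The theorem shows that $\mathcal M$ is holonomic.

Put $q=1+|\iota|^2=e^{2r}$. The twist $\mathcal M'=\C(s)\otimes\mathcal M[q^{-1}]\,q^{-s}$ is holonomic on $\{q\ne0\}$ over the field $\C(s)$. By means of the invariant volume form, its top de Rham cohomology is $\mathcal M'/\fg\mathcal M'$. This space has finite dimension, so there is a relation
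\[
\sum_kc_k(s)\,q^{-s-k}\Psi=\sum_jY_j\Phi_j,\qquad\Phi_j\in\mathcal M[q^{-1}][s]\,q^{-s},
\]
with finitely many polynomials $c_k$, not all zero.

Regular functions are $O(q^C)$ on $Z$, and all derivatives of $F$ are subexponential. So $\Phi_j$ and $Y_j\Phi_j$ are integrable when $\operatorname{Re}s$ is large. Then $\int Y_j\Phi_j\,dx=0$, by invariance of the measure. The function $\zeta(s)=\int\Psi q^{-s}dx$ is holomorphic for $\operatorname{Re}s>0$, and it therefore satisfies $\sum_kc_k(s)\zeta(s+k)=0$. This recurrence continues it meromorphically to $\C$. Since $\zeta(s)=\|F\|_s^2$ for $s>0$, the lemma is proved.
\end{proof}

\end{document}
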